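\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmrk}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\dv}{div}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fg}{\mathfrak{g}}
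\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fX}{\mathfrak{X}}

\title[Mod $p$ Hecke eigenvalues via Hasse invariants]{Mod $p$ Hecke eigenvalues over function fields\\ via Hasse invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split, simply connected, almost simple group over a function field of characteristic $p$, where $p$ exceeds twice the Coxeter number. We ask which systems of characters of the spherical mod $p$ Hecke algebras come from unramified cusp forms. We show that every generically ordinary, non-Eisenstein cuspidal system is given by Hasse invariants which satisfy one Cartier operator equation for each simple root. Conversely, we show that nondegenerate solutions of these equations come from cusp forms. This follows from an analogue of Serre's modularity conjecture, valid in all Dynkin types, in which Galois representations are replaced by flat bundles with two flags. In particular, every oper for the dual group with regular nilpotent $p$-curvature is modular.
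\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\F_q$, where $q=p^m$. Let $G$ be a split, simply connected, almost simple group with Coxeter number $h$. \emph{We assume throughout that $p>2h$.} Let $H$ be the adjoint dual group, with opposite Borel subgroups $B=TU$ and $B^-=TU^-$. We write $\alpha_i$ for the simple roots of $H$, $\delta$ for the sum of its positive roots, and $\rho$ for the cocharacter with $\langle\alpha_i,\rho\rangle=1$. Let $\Lambda^+\subset X^*(T)$ be the monoid of dominant weights. It is also the monoid of dominant cocharacters of $G$.

For a closed point $x\in X$ and $\lambda\in\Lambda^+$, let $T_{x,\lambda}$ be the sum of the spherical double cosets at $x$ indexed by the dominant $\mu\le\lambda$. Modulo $p$ these operators satisfy $T_{x,\lambda}T_{x,\mu}=T_{x,\lambda+\mu}$. This is Herzig's mod $p$ Satake isomorphism \cite{He}. Cass \cite{Ca1,Ca2} realized $T_{x,\lambda}$ by a simple perverse $\F_p$-sheaf and lifted it to a central sheaf on the affine flag variety, with a mod $p$ Langlands correspondence as the eventual aim.

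We study the global form of that correspondence. Put $\F=\overline{\F}_p$. An \emph{eigensystem} is a collection $a=(a_x)$ of homomorphisms of monoids $a_x\colon\Lambda^+\to(\F,\times)$. Fix an embedding $\Qb\subset\Qb_p$. We call $a$ \emph{cuspidal} if there is a cuspidal Hecke eigenform $\Bun_G(\F_q)\to\Qb$ whose $T_{x,\lambda}$-eigenvalue reduces to $a_x(\lambda)$ for all $x$ and $\lambda$. Describing the cuspidal eigensystems is the analogue of Serre's modularity problem when the coefficients and the function field have the same characteristic.

\subsection{Main results}
For an $\F_p$-algebra $A$ put $X_A=X\times_{\F_p}\operatorname{Spec}A$, and let $\Phi\colon X_A\to X_A$ be the base change of the absolute Frobenius of $X$. It permutes the $m$ components of $X_\F$ cyclically. Let $\Omega=\Omega^1_{X_A/A}$. For a line bundle $M$ we have the $A$-linear Cartier operator
$$C\colon\Phi_*(\Phi^*M\otimes\Omega)\to M\otimes\Omega .$$
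If $\cL$ is a $T$-torsor and $\lambda\in X^*(T)$, we write $\cL_\lambda$ for the associated line bundle.

\begin{defn}
A \emph{Hasse datum} is a $T$-torsor $\cL$ on $X_\F$ with a rational isomorphism $\varphi\colon\Phi^*\cL\dashrightarrow\cL$ such that $\varphi_\lambda\colon\Phi^*\cL_\lambda\to\cL_\lambda$ is regular for all $\lambda\in\Lambda^+$.
\end{defn}

There are effective $\mathbb Q$-divisors $D_i$ with $\dv\varphi_\lambda=\sum_i\langle\lambda,\alpha_i^\vee\rangle D_i$. If $x$ has residue field of order $q_x=p^n$, the $n$th iterate of $\varphi_\lambda$ acts on $\cL_\lambda|_{x_\F}$ by a scalar $a_x(\lambda)$. These scalars form the eigensystem of the datum. For each simple root we define a Selmer group
$$\Sel_i=\{\theta\in H^0(X_\F,\cL_{\alpha_i}\otimes\Omega)\ :\ C(\varphi_{\alpha_i}^{-1}\theta)=\theta\}.$$
A solution which vanishes on one component of $X_\F$ vanishes on the next. So a nonzero element of $\Sel_i$ is nonzero on every component.

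\begin{thm}\label{thmA}
Let $a$ be a cuspidal eigensystem. Suppose that for every nonzero $\lambda\in\Lambda^+$ there are closed points $x,y$ with $a_x(\lambda)\ne0$ and $a_y(\lambda)=0$. Then $a$ is the eigensystem of a Hasse datum with $\Sel_i\neq0$ for all $i$.
\end{thm}

The two hypotheses are what we mean by \emph{generically ordinary} and \emph{non-Eisenstein}. For the converse, call a Hasse datum \emph{regular} if the $D_i$ are nonzero reduced divisors whose images in $X$ are pairwise disjoint. The next theorem reduces automorphy for $G$ to one linear equation for each vertex of the Dynkin diagram.

\begin{thm}\label{thmB}
Let $a$ be the eigensystem of a regular Hasse datum.
\begin{enumerate}[\normalfont(i)]
\item If $a$ is cuspidal, then $\Sel_i\ne0$ for all $i$.
\item If each $\Sel_i$ is spanned by a single form with no zero on $D_i$, then $a$ is cuspidal.
\end{enumerate}
Thus, if for every $i$ no nonzero element of $\Sel_i$ has a zero on $D_i$, then $a$ is cuspidal if and only if all the $\Sel_i$ are nonzero.
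\end{thm}

Part (ii) comes from a modularity theorem for the following objects, which take the place of mod $p$ Galois representations. They are $H$-zips \cite{PWZ} with a compatible connection. Write $\fg=\operatorname{Lie}H=\bigoplus\fg_n$ for the grading by $\rho$.

\begin{defn}\label{param}
A \emph{parameter} over an $\F_p$-algebra $A$ is an $H$-torsor $\cP$ on $X_A$ with a connection $\nabla$, reductions $\cP_{B^-}$ and $\cP_B$, and an isomorphism $\phi\colon\Phi^*\cL\to\cP_B/U$, where $\cL=\cP_{B^-}/U^-$, such that:
\begin{enumerate}[(a)]
\item In frames of $\cP_{B^-}$ the connection form lies in $\fg_{\le1}\otimes\Omega$. Its component in $\fg_1$ defines $\theta=(\theta_i)$ with $\theta_i\in H^0(\cL_{\alpha_i}\otimes\Omega)$.
\item $\cP_B$ is horizontal, and $\phi$ is horizontal for the canonical connection on $\Phi^*\cL$.
\item The $p$-curvature, which takes values in $\fu$ by (b), equals $-\Phi^*\theta$ modulo $[\fu,\fu]$.
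\end{enumerate}
\end{defn}

If every $\theta_i$ is nonzero on every component, the relative position of the two reductions defines a Hasse datum with $\theta_i\in\Sel_i$ (Lemma \ref{ordinary}).

\begin{thm}\label{thmC}
Let $\cP$ be a parameter over $\F$ with every $\theta_i$ nonzero on every component. Suppose that
\begin{enumerate}[\normalfont(i)]
\item $D_i\ne0$ for all $i$;
\item $\dim\Sel_i=1$ for all $i$;
\item $\varphi_\delta$ vanishes to order less than $p$ at each point where some $\theta_i$ vanishes.
\end{enumerate}
Then the eigensystem of $\cP$ is cuspidal. It comes from a cusp form with irreducible Langlands parameter.
\end{thm}

We first lift $\cP$ to an $F$-isocrystal. Following the strategy of de Jong \cite{dJ2} and Khare--Wintenberger \cite{KW}, we present a deformation ring with as many relations as variables and prove that it is finite modulo $p$. The finiteness holds because the Cartier equations force the Hecke eigenvalues to be integral at every valuation of the coefficient field. We then apply Drinfeld's theorem on companions \cite{Dr} and the recent proof of unramified Langlands reciprocity \cite{GR,OAI}.

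The closest earlier work is that of Mochizuki \cite{Mo}, who lifted ordinary nilpotent indigenous bundles to Frobenius crystals; this concerns opers for $H=\mathrm{PGL}_2$. Bouw--Wewers \cite{BW} related such bundles to logarithmic forms. Our divided Frobenius is that of Faltings \cite{Fa} and of the Higgs--de Rham flow \cite{LSZ2}, written with a display group as in \cite{BP}. Theorem \ref{thmA} is an integral refinement of the extremal case of the slope bounds of V.~Lafforgue \cite{La1} and Drinfeld--Kedlaya \cite{DK}. B\"ockle \cite{Bo} found that rank one crystals govern the Hecke eigenvalues of Drinfeld modular forms.

\begin{rmrk}
These results fall short of a complete classification. They do not treat eigensystems for which some $a_x(\lambda)$ vanishes at every $x$, and the converse is not proved when a Selmer group has dimension greater than one. The preprint \cite{OAI} is used only in the last step of the proof of Theorem \ref{thmC}. Theorem \ref{thmA} and the lifting results of Section \ref{S3} do not depend on it.
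\end{rmrk}

\subsection{Applications to opers and Frobenius splittings}
An $H$-oper is a triple $(\cP,\nabla,\cP_{B^-})$ as in Definition \ref{param}(a) for which the $\theta_i$ vanish nowhere. For opers the hypotheses of Theorem \ref{thmC} are automatic.

\begin{cor}\label{coroper}
Let $g\ge2$. Every $H$-oper on $X_\F$ whose $p$-curvature is everywhere regular nilpotent underlies a parameter, and its eigensystem is cuspidal.
\end{cor}

The opers on the $m$ components of $X_\F$ may be chosen independently. The corresponding case of Theorem \ref{thmB} can be stated without bundles for $H$. Call a rational section $s$ of $\Omega^{1-p}=\Phi^*\Omega^{-1}\otimes\Omega$ a \emph{rational Frobenius splitting} if $C(s)=1$.

\begin{cor}\label{corsplit}
Let $(\cL,\varphi)$ be a regular Hasse datum such that each $\cL_{\alpha_i}$ has degree $2-2g$ on every component. Its eigensystem is cuspidal if and only if there are isomorphisms $\cL_{\alpha_i}\cong\Omega^{-1}$ under which every $\varphi_{\alpha_i}^{-1}$ is a rational Frobenius splitting.
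\end{cor}

We also obtain a uniform bound on the number of non-ordinary places.

\begin{cor}\label{corbound}
Let $a$ be as in Theorem \ref{thmA} and let $\lambda\in\Lambda^+$. There are at most $m(p-1)(2g-2)\langle\lambda,\rho\rangle$ closed points $x$ with $a_x(\lambda)=0$.
\end{cor}

\section{Construction of the functor $\Psi$}

\subsection{Notation}
Let $k\subset\F$ be a finite field containing $\F_q$, to be enlarged when necessary, and let $W=W(k)$. We regard $H$ as a split group over $\Z_p$, with Chevalley basis $(e_\alpha)$ and Weyl modules $V_\lambda$. Note that $\fg_n=0$ for $|n|\ge h$.

We use the following standard consequences of $p>2h$. The Killing form on $\fg_k$ is nondegenerate. The exponential $\fu\to U$ is an isomorphism of schemes, and $(\ad c)^p=0$ for $c\in\fu$. If $e=\sum c_ie_{\alpha_i}$ with all $c_i$ nonzero, then $\ad e$ is injective on $\fg_n$ for $n\le0$ \cite{Sp}, and $B$ is the only Borel subgroup containing $\exp(e)$.

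Choose a smooth projective lift $\fX$ of $X$ to $W(\F_q)$. For a complete noetherian local $W$-algebra $A$ with residue field $k$, let $\fX_A$ be the formal completion of $\fX\times_{\Z_p}\operatorname{Spec}A$ along $X_k$. Local Frobenius lifts $\sigma$ on $\fX$ are extended $A$-linearly. A frame change by $u$ sends a connection form $a$ to $\Ad(u^{-1})a+u^{-1}du$.

\subsection{Displays}
For a $p$-adically complete flat $\Z_p$-algebra $R$ put
$$\cG(R)=\{u\in H(R):\rho(p)^{-1}u\rho(p)\in H(R)\}.$$
Such a $u$ lies in $B^-$ modulo $p$, so it is uniquely of the form $vt\rho(p)u'\rho(p)^{-1}$ with $(v,t,u')\in(U^-\times T\times U)(R)$. Thus $\cG$ is represented by a smooth formal group scheme. It has two homomorphisms to $H$, namely $\tau(u)=u$ and $\varsigma(u)=\rho(p)^{-1}u\rho(p)$, and these identify its special fiber with $B^-\times_TB$. Its Lie algebra is contained in the $\cG$-module
$$\fm=\fg\cap p^{-1}\Ad(\rho(p))\fg=\bigoplus_{n\le1}\fg_n\oplus\bigoplus_{n\ge2}p^{n-1}\fg_n .$$
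Let $\tau\colon\fm\to\fg$ be the inclusion and put $\varsigma_1=p\Ad(\rho(p)^{-1})\colon\fm\to\fg$. These maps identify $\fm/p$ with $\fg_{\le1}\times_{\fg_1}\fu$.

\begin{defn}
A \emph{display} $\cD$ over $A$ is a $\cG$-torsor $\cQ$ on $\fX_A$ together with a form $a\in\fm\otimes\Omega$ for each local frame, transforming as a connection form.
\end{defn}

Applying $\tau$ gives an $H$-torsor with connection, which we denote by $\iota(\cD)$.

\subsection{The definition of $\Psi$}
Let $z$ be a local coordinate and $\sigma$ a local Frobenius lift. In a frame of $\cQ$ write $\varsigma_1(a)=c\,dz$. Locally we define $\Psi(\cD)$ to be $\sigma^*\varsigma_*\cQ$ with connection form
$$\sigma(c)\,\frac{d\sigma(z)}p .$$
For a second lift $\sigma'$ put $\zeta=(\sigma(z)-\sigma'(z))/p$. We glue by the endomorphism of $\fg\otimes\cO$ given by
\begin{equation}\label{taylor}
\sum_{n\ge0}\frac{\zeta^n}{n!}\,\sigma'\big((p\partial_z+\ad c)^n(1)\big).
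\end{equation}

\begin{lem}
These formulas define a functor $\Psi$ from displays to $H$-torsors with connection, compatible with base change in $A$. Modulo $p$ the series \eqref{taylor} equals $\exp(\zeta\,\Phi^*c)$.
\end{lem}

\begin{proof}
Regard the entries of $(p\partial_z+\ad c)^n(1)$ as polynomials over $\Z_p$ in the coordinates of $a/dz\in\fm$ and their derivatives. For $j\le0$, the part of $p\partial_z+\ad c$ which shifts the grading by $j$ is divisible by $p^{1-j}$. The total shift is at most $2h-2$, so these polynomials are divisible by $p^{n-2h+2}$ when $n\ge2h-2$. For $n\ge p$ the integer $n-2h+2-v_p(n!)$ is positive, and it tends to infinity. Hence \eqref{taylor} has a meaning for every $A$ and has the stated reduction.

Suppose $A$ is flat. After inverting $p$, multiplication by $\rho(p)^{-1}$ identifies $\tau_*\cQ$ with $\varsigma_*\cQ$. It carries the pullback connection on $\sigma^*\iota(\cD)$ to the connection above, and it carries the Taylor isomorphism $\sigma^*\iota(\cD)\to\sigma'^*\iota(\cD)$ to \eqref{taylor}. Therefore the gluing maps are horizontal, satisfy the cocycle condition, and do not depend on the frame or the coordinate. They lie in $H$ because $H$ is closed in $\mathrm{GL}(\fg)$.

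In general, write $A$ as a quotient of a power series ring over $W$. Connection forms and frame changes lift locally to that ring, so the same identities hold over $A$.
\end{proof}

\subsection{First properties of $\Psi$}
A \emph{fixed point} over $A$ is a display $\cD$ with an isomorphism $\Psi(\cD)\cong\iota(\cD)$.

\begin{lem}\label{fixed}
If $pA=0$, fixed points over $A$ are equivalent to parameters on $\fX_A$.
\end{lem}

\begin{proof}
A display consists of a triple $(\cP,\nabla,\cP_{B^-})$ as in Definition \ref{param}(a), a $B$-torsor $\cP'$ with a $\fu$-valued Higgs field $c\,dz$, and an isomorphism $\cP'/U\cong\cL$ carrying the class of $c\,dz$ modulo $[\fu,\fu]$ to $\theta$. For $\sigma(z)=z^p$, the object $\Psi(\cD)$ is locally induced from $\Phi^*\cP'$ with the connection $\nabla^{\rm can}+z^{p-1}\Phi^*c\,dz$. The gluing maps lie in $U$. By Jacobson's formula the $p$-curvature evaluated on $\partial_z$ is $-\Phi^*c$.

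It suffices to show that this construction is an equivalence from pairs $(\cP',c\,dz)$ to $B$-torsors with a connection whose $p$-curvature lies in $\fu$. Both sides are stacks, so we may work on a chart. If $\psi=\nabla_{\partial_z}^p$ lies in $\fu$, then $\nabla+z^{p-1}\psi\,dz$ has $p$-curvature $\psi-\psi=0$, and $\psi$ is horizontal for it. Cartier descent of the torsor and of $-\psi$ gives the inverse functor.
\end{proof}

The equivalence in this proof is the inverse Cartier transform of Ogus--Vologodsky \cite{OV}, in the form given in \cite{LSZ1,SSW}.

\begin{lem}\label{ordinary}
Let $\cP$ be a parameter over $k$ with every $\theta_i$ nonzero on every component. Then its two reductions are transversal on a dense open set $X^\circ$, and the composites
$$\varphi_\lambda\colon\Phi^*\cL_\lambda\xrightarrow{\phi}(\cP_B/U)_\lambda\subset V_\lambda(\cP)\to\cL_\lambda$$
define a Hasse datum. On $X^\circ$ we have $\cP=\cL\times^TH$ and $\nabla=\nabla_\varphi+\theta$, where $\nabla_\varphi$ is the connection on $\cL$ for which $\varphi$ is horizontal. For a connection of this form, condition {\rm(c)} is equivalent to $C(\varphi_{\alpha_i}^{-1}\theta_i)=\theta_i$ for all $i$. The same description holds for deformations of $\cP$ in characteristic $p$.
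\end{lem}

\begin{proof}
Over a separable extension of a function field of $X_k$, choose a frame of $\cP_{B^-}$ in which the other flag is $vB$, with $v$ in the Weyl group. The connection form lies in $\Ad(v)\fb$ and has a nonzero component along each $\alpha_i$. Hence $v=1$.

Where the reductions are transversal, their intersection is a $T$-torsor isomorphic to $\cL$. In its frames the connection form lies in $\fb\cap\fg_{\le1}=\fg_0\oplus\fg_1$. This gives $\nabla=\nabla_\varphi+\theta$. In a frame obtained by applying $\varphi\Phi^*$ to a frame of $\cL$, the connection form is $\sum\eta_ie_{\alpha_i}$ with $\eta_i=\varphi_{\alpha_i}^{-1}\theta_i$. The $\alpha_i$-component of the $p$-curvature is then $\partial_z^{p-1}(\eta_i/dz)=-\Phi^*(C(\eta_i)/dz)$.
\end{proof}

\section{Proofs}\label{S3}

Until Section \ref{S3.4} we fix a parameter $\cP$ over $k$ satisfying the hypotheses of Theorem \ref{thmC}. Let $\cD$ be the corresponding display.

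\subsection{The deformation ring}
Index the components of $X_k$ by $j\in\Z/m$, so that $\Phi$ maps component $j$ to component $j+1$. Let $d_j(\lambda)$ be the degree of $\cL_\lambda$ on component $j$. For nonzero $\lambda\in\Lambda^+$ we have $d_j(\lambda)\ge p\,d_{j+1}(\lambda)$, and by hypothesis (i) one of these inequalities is strict. Going around the cycle gives $d_j(\lambda)>p^md_j(\lambda)$. Hence
\begin{equation}\label{neg}
d_j(\lambda)<0\quad\text{for all $j$ and all nonzero }\lambda\in\Lambda^+ .
\end{equation}
Consider the complexes in degrees $0$ and $1$
$$E_n=\big[\fg_n(\cL)\xrightarrow{\ad\theta}\fg_{n+1}(\cL)\otimes\Omega\big].$$

\begin{lem}\label{vanish}
$H^0(E_n)=H^2(E_n)=0$ for all $n$.
\end{lem}

\begin{proof}
By Serre duality and the Killing form, $H^2(E_n)$ is dual to $H^0(E_{-n-1})$. For $n\le0$ the map $\ad\theta$ is injective. So let $n\ge1$, and suppose that $s\in H^0(E_n)$ is nonzero on some component.

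At a geometric generic point of that component, trivialize $\cL$ and $\Omega$. Then $s$ is an unstable vector of $\fg$. Its Kempf parabolic $P(s)$ contains the stabilizer of $s$ \cite{Ke}. In particular it contains $\exp(\theta)$, so $P(s)\supset B$. Every maximal torus of $P(s)$ contains an optimal cocharacter. The one in $T$ is dominant, since its parabolic is $P(s)$.

Under an invariant inner product, this cocharacter is proportional to the point nearest to the origin in the convex hull of the $T$-weights of $s$. Hence some monomial in the nonzero root coordinates of $s$ has a nonzero dominant weight $\lambda$. This monomial is a nonzero section of $\cL_\lambda$, contradicting \eqref{neg}.
\end{proof}

\begin{prop}\label{ring}
The deformations of the fixed point $\cD$ are pro-represented by a ring of the form
$$R=W[\![t_1,\dots,t_N]\!]/(f_1,\dots,f_N).$$
\end{prop}

\begin{proof}
Infinitesimal automorphisms, deformations and obstructions of $\iota(\cD)$ are governed by $H^0$, $H^1$ and $H^2$ of the de Rham complex of $\fg(\cP)$. The reduction $\cP_{B^-}$ filters this complex with graded pieces $E_n$, $n\in\Z$.

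For $\cD$ the corresponding complex is $[(\operatorname{Lie}\cG)(\cQ)\to\fm(\cQ)\otimes\Omega]$ on $X_k$. It maps onto
$$[\fb^-(\cP_{B^-})\xrightarrow{\nabla}\fg_{\le1}(\cP_{B^-})\otimes\Omega]
\quad\text{with kernel}\quad
[\fu(\cP')\xrightarrow{\ad c\,dz}\fg_{\ge2}(\cP')\otimes\Omega].$$
These are filtered by the $E_n$ with $n\le0$ and $n\ge1$, respectively.

By Lemma \ref{vanish}, both problems are unobstructed and have no infinitesimal automorphisms. Both tangent spaces have dimension $N=\sum_n\dim H^1(E_n)$. So both are pro-represented by power series rings over $W$ in $N$ variables. The functors $\iota$ and $\Psi$ give two maps from the deformation space of $\cD$ to that of $\iota(\cD)$. Their equalizer is cut out by $N$ equations, and it classifies the deformations of the fixed point.
\end{proof}

\subsection{Rigidity of Hasse data}
Hasse data and Selmer groups make sense over any field containing $k$.

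\begin{lem}\label{rigid}
Let $(\cL,\varphi)$ be a Hasse datum over a field $K\supset k$ with $\Sel_i\ne0$ for all $i$. Then all $a_x(\lambda)$ are algebraic over $k$, and the divisors $\dv\varphi_\lambda$ are supported on points algebraic over $k$.
\end{lem}

\begin{proof}
We may assume $K$ is finitely generated, and we may replace it by finite extensions. Choose nonzero $\theta_i\in\Sel_i$. Let $V$ be a discrete valuation ring with fraction field $K$. The torsor $\cL$ extends to the regular scheme $X_V$. Let $v_j$ denote the order along component $j$ of the special fiber. Since the $\alpha_i$ form a basis of $X^*(T)$, we can choose the extension so that $v_j(\theta_i)=0$ for all $i$ and $j$. The Cartier operator is defined over $V$, so
$$0=v_{j+1}(\theta_i)\ge v_j(\varphi_{\alpha_i}^{-1}\theta_i)=-v_j(\varphi_{\alpha_i}).$$
Every $\lambda\in\Lambda^+$ is a sum of simple roots. Thus $\varphi_\lambda$ is regular on $X_V$, and $a_x(\lambda)\in V$. As $V$ is arbitrary, $a_x(\lambda)$ is algebraic over $k$.

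Suppose $\varphi_\lambda$ vanishes at a transcendental point $w\in X(K)$. Choose $x$ with $a_x(\lambda)\ne0$, and choose $V$ so that $w$ specializes to a point over $x$. Then $a_x(\lambda)$ lies in the maximal ideal of $V$. This is impossible for a nonzero algebraic element.
\end{proof}

\begin{prop}\label{flat}
The ring $R$ is finite and flat over $W$.
\end{prop}

\begin{proof}
It suffices to show that $R/p$ is artinian, for then $p,f_1,\dots,f_N$ is a regular sequence. If it is not, then after enlarging $k$ there is a nonconstant local homomorphism $R\to A=k[\![s]\!]$. By Lemma \ref{fixed} we get a deformation $\widetilde\cP$ of the parameter. We show that it is constant, by means of isomorphisms which are the identity modulo $s$.

\emph{Step 1.} The Hasse datum $(\widetilde\cL,\widetilde\varphi)$ and the forms $\widetilde\theta_i$ are algebraizable. The divisors $\dv\widetilde\varphi_\lambda$ are flat over $A$, so they are constant by Lemma \ref{rigid}. The endomorphism $1-\Phi^*$ of the Picard scheme of $X_k$ has finite kernel. Indeed it is injective on degrees, and on the Jacobians $(\Phi^*)^m$ is dual to the $q$-Frobenius, so its eigenvalues have absolute value $\sqrt q$. As $A$ is reduced, $\widetilde\cL$ is constant.

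Now $\widetilde\varphi=c\varphi$ with $c=(c_j)\in T(A)^m$ and $c\equiv1\bmod s$. The eigenvalue $a_x(\lambda)$ is multiplied by $\lambda(\prod_jc_j)^{\deg x}$. Lemma \ref{rigid} gives $\prod_jc_j=1$. So we can make $c=1$ by an automorphism of $\widetilde\cL$.

\emph{Step 2.} By hypothesis (ii), $\widetilde\theta_i$ is a multiple of $\theta_i$ by a unit of $A$. Acting by $T(A)$ we arrange that $\widetilde\theta=\theta$. Lemma \ref{ordinary} now gives an isomorphism $\gamma\colon\cP\otimes A\to\widetilde\cP$ over $X^\circ$. It induces the global isomorphism of $T$-torsors just constructed.

\emph{Step 3.} Let $w\notin X^\circ$, with local ring $\cO_w$ and fraction field $K_w$. Suppose that $\gamma$ extends over $w$ modulo $s^n$. Compare $\gamma$ with any regular lift of this extension modulo $s^{n+1}$. The difference has a well-defined polar part
$$\xi\in\fg(\cP)\otimes K_w/\cO_w .$$
Since $\gamma$ is horizontal, $\nabla\xi=0$. Choosing the regular lift compatibly with $\cP_B$ and $\phi$ shows that $\xi$ has values in $\fu(\cP_B)$. Choosing it compatibly with $\cP_{B^-}$ shows that $\xi$ has values in $\fb^-(\cP_{B^-})$.

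If no $\theta_i$ vanishes at $w$, then $\ad\theta$ is fiberwise injective on the graded pieces of $\fb^-$, and $\nabla\xi=0$ forces $\xi=0$. Otherwise, note that $\xi$ is killed by the map $\fu(\cP_B)\to\fg(\cP)/\fb^-(\cP_{B^-})$, whose determinant is $\varphi_\delta$. By hypothesis (iii) its pole order is less than $p$. But $\nabla\xi=0$ forces the pole order to be divisible by $p$. Again $\xi=0$.

By induction $\gamma$ extends over $X_k$ modulo every power of $s$. So $R\to A$ is constant, a contradiction.
\end{proof}

\subsection{From parameters to cusp forms}
By an \emph{$H$-isocrystal} we mean an exact tensor functor from representations of $H$ to convergent $F$-isocrystals on $X$ with coefficients in $\Qb_p$. An $H$-isocrystal or an $\ell$-adic $H$-local system is \emph{irreducible} if its monodromy group lies in no proper parabolic subgroup. Fix $\ell\ne p$ and an embedding $\Qb\subset\Qb_\ell$.

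Let $\chi_\lambda$ be the character of $V_\lambda$, and let $S_{x,\lambda}$ be the Hecke operator with Satake transform $q_x^{\langle\lambda,\rho\rangle}\chi_\lambda$. We use the following known results.

\begin{enumerate}[(A)]
\item The operator $S_{x,\lambda}$ is integral, and $S_{x,\lambda}\equiv T_{x,\lambda}\bmod p$. Indeed its coefficients are Kazhdan--Lusztig polynomials with constant term $1$, evaluated at $q_x$ \cite{Gr}.
\item The Satake parameters of a cuspidal eigenform are the Frobenius classes of a semisimple $H$-local system \cite{La2}.
\item A semisimple $H$-local system with algebraic Frobenius classes has a companion $H$-isocrystal with the same classes. An irreducible $H$-isocrystal has algebraic Frobenius classes and an irreducible companion $H$-local system. When the monodromy group has semisimple identity component, this is \cite[\S\S1.4, 1.5, 7]{Dr}, which rests on \cite{Ab}. One reduces to that case by a constant twist with values in the connected center of the monodromy group. This center is trivial for irreducible objects.
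\item The Frobenius classes of an irreducible $H$-local system are the Satake parameters of a nonzero cuspidal eigenform on $\Bun_G(\F_q)$.
\end{enumerate}

To obtain (D), recall that by \cite[\S1.5]{GR} and the full support theorem of \cite{OAI} there is a Hecke equivariant isomorphism
$$\operatorname{Funct}_c(\Bun_G(\F_q),\Qb_\ell)\cong\Gamma(\mathrm{LS}_H^{\rm arithm},\omega).$$
The characteristic hypotheses of these papers hold for $p>2h$. An irreducible local system has finite automorphism group, and its classifying stack is a connected component of $\mathrm{LS}_H^{\rm arithm}$ \cite[\S24.1]{AG}. This component contributes a compactly supported eigenfunction, which is cuspidal by \cite[Prop.~8.23]{La2}.

\begin{proof}[Proof of Theorem \ref{thmC}]
By Proposition \ref{flat} the fixed point lifts to the ring of integers $\cO_E$ of a finite extension $E/\mathbb Q_p$. Let $\varpi$ be a uniformizer and let $(\widetilde\cP,\nabla)$ be the underlying torsor with connection. It is algebraizable. The connection is topologically quasi-nilpotent, because its $p$-curvature modulo $\varpi$ is nilpotent.

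The fixed point isomorphism gives horizontal maps $F\colon\sigma^*\widetilde\cP\to\widetilde\cP$ after inverting $p$, compatible with the Taylor isomorphisms. In local frames they have the form $F=u\rho(p)^{-1}$ with $u\in H(\cO)$. We thus obtain an $H$-isocrystal $\cE$.

The map $p^{\langle\lambda,\rho\rangle}F$ preserves the lattice $V_\lambda(\widetilde\cP)$. Its reduction is the composite
$$\Phi^*V_\lambda(\cP)\to\Phi^*\cL_\lambda\xrightarrow{\phi}(\cP_B/U)_\lambda\subset V_\lambda(\cP).$$
Taking the trace of its iterate at $x$ gives
\begin{equation}\label{trace}
q_x^{\langle\lambda,\rho\rangle}\chi_\lambda(\Frob_x)\equiv a_x(\lambda)\bmod\varpi .
\end{equation}

We claim that $\cE$ is irreducible. If not, then after enlarging $E$ the bundle $\fg(\widetilde\cP)_E$ has a horizontal subbundle whose fibers are nilradicals of proper parabolic subalgebras. It has degree zero on each component. Extend it to a saturated subsheaf over $\cO_E$ and reduce modulo $\varpi$. We get a $\nabla$-stable subsheaf $\mathfrak n\subset\fg(\cP)$ of degree zero.

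The filtration given by $\cP_{B^-}$ yields a subsheaf $\operatorname{gr}\mathfrak n\subset\fg(\cL)$ of degree zero which is stable under $\ad\theta$. Flag varieties are proper, so on a given component the generic fiber of $\operatorname{gr}\mathfrak n$ is again the nilradical of a proper parabolic $P$. It is graded, so $P$ contains the image of $\rho$ and hence $T$. Stability under $\ad\theta$ now gives stability under each $\ad e_{\alpha_i}$, so $P\supset B$. If $\mu$ is the sum of the roots in the nilradical, then $\mu$ is nonzero and dominant, and $\deg\cL_\mu\ge\deg\operatorname{gr}\mathfrak n=0$. This contradicts \eqref{neg}.

By (C) and (D) there is a cuspidal eigenform whose Satake parameters are the Frobenius classes of $\cE$. The space of cusp forms is defined over $\mathbb Q$, so the eigenform can be taken with values in $\Qb$. The theorem follows from (A) and \eqref{trace}.
\end{proof}

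\subsection{From cusp forms to Hasse data}\label{S3.4}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $\cE$ be an $H$-isocrystal attached to the cusp form by (B) and (C). It is defined over a finite extension $E/\mathbb Q_p$, with uniformizer $\varpi$ and residue field $k$.

\emph{Step 1: the generic slopes.} The coefficients of the characteristic polynomial of $q_x^{\langle\lambda,\rho\rangle}\Frob_x$ on $V_\lambda$ are integral combinations of eigenvalues of the $S_{x,\mu}$. They are therefore algebraic integers, as in \cite{La1}. So all slopes of $V_\lambda(\cE)$ at closed points are at least $-\langle\lambda,\rho\rangle$. This value is attained wherever $a_x(\lambda)\ne0$. By the specialization theorem \cite{Ka}, it is the smallest generic slope for every $\lambda$.

Let $\cO$ be the completed semilocal ring of $\fX\times_{\Z_p}\cO_E$ at the generic points of $X_k$, and put $L=\cO[1/p]$. Give $L$ the maximum of the norms on its $m$ factors. Choose a coordinate $z$ and let $\sigma(z)=z^p$. The slope filtration \cite{Ka} is horizontal and compatible with tensor products, so it reduces $\cE$ to $B$ over $L$. In a suitable frame the Frobenius and the connection form are
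$$F=t\,u\,\rho(p)^{-1},\qquad u=\prod_{\alpha>0}\exp(u_\alpha e_\alpha),\qquad b=b_0+\sum_{\alpha>0}b_\alpha e_\alpha ,$$
where the product is ordered by height and $t\in T(L)$ has slope zero. After changing the frame by a constant element of $T(E)$ on each factor, we have $t\in T(\cO)$.

\emph{Step 2: a normal form.} Let $\alpha$ have height $n$. The frame change $\exp(p^nye_\alpha)$ adds $\sigma(y)-p^n\alpha(t)^{-1}y$ to $u_\alpha$. It leaves the other coordinates of height at most $n$ unchanged. We have $L=\bigoplus_{0\le j<p}\sigma(L)z^j$. So by successive approximation and induction on the height we can arrange that
$$u_\alpha\in\bigoplus_{0<j<p}\sigma(L)z^j\quad\text{for all }\alpha .$$
For such an element $u_\alpha$ and any form $\eta$ we have
\begin{equation}\label{norm}
|p^{-1}\sigma^*\eta-du_\alpha|=\max(|\eta|,|u_\alpha|).
\end{equation}
To see this, scale the right side to $1$ and reduce modulo $\varpi$. The Cartier operator sends the form on the left to $\bar\eta$. If $\bar\eta=0$, then $\bar u_\alpha\neq0$ and so $d\bar u_\alpha\ne0$.

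Horizontality of $F$ says that the frame change $tu$ carries $b$ to $\Ad(\rho(p)^{-1})\sigma^*b$. In degree zero this reads $b_0+t^{-1}dt=\sigma^*b_0$. Since $\sigma^*$ is divisible by $p$ on forms, $b_0$ is integral. For $\alpha$ of height $n$ it reads
\begin{equation}\label{hor}
p^{-n}\sigma^*b_\alpha-du_\alpha=\alpha(t)^{-1}b_\alpha+\alpha(\sigma^*b_0)u_\alpha+r_\alpha .
\end{equation}
Here $r_\alpha$ is a polynomial with integral coefficients, homogeneous of weight $\alpha$, in the $u_\beta$, $du_\beta$, $b_\beta$ with $\beta$ of smaller positive height. In particular $r_\alpha=0$ if $n=1$. From \eqref{norm} we obtain
\begin{equation}\label{est}
|u_\alpha|\le|b_\alpha|\ \text{ if }n=1,\qquad \max(|u_\alpha|,|p^{1-n}b_\alpha|)=|r_\alpha|\ \text{ if }n\ge2 .
\end{equation}

\emph{Step 3: $b_{\alpha_i}\ne0$.} Suppose $b_{\alpha_i}=0$. By \eqref{est} and induction, $u_\alpha=b_\alpha=0$ whenever $\alpha_i$ occurs in $\alpha$. Let $\lambda\in\Lambda^+$ be a nonzero multiple of the $i$th fundamental weight. The projection of $V_\lambda$ onto its highest weight line then commutes with $F$ and $\nabla$ over $L$.

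Restriction of $F$-isocrystals to the generic point is fully faithful (\cite{dJ1}, \cite[\S2.5]{DK}), so this projection extends to $X$. Its image has rank one and constant slope $-\langle\lambda,\rho\rangle$. Its kernel has strictly larger slopes at the generic point, hence at every point. Thus $a_y(\lambda)\ne0$ for all $y$, contrary to the hypothesis.

A frame change by $T(E)$ preserves the normal form, and we use it to make $|b_{\alpha_i}|=1$ for all $i$. By \eqref{est} and induction, $u\in U(\cO)$ and $b\in\fm\otimes\Omega$. Let $\theta_i\ne0$ be the reduction of $b_{\alpha_i}$. Applying $C$ to the reduction of \eqref{hor} gives
\begin{equation}\label{cart}
\theta_i=C(\alpha_i(\bar t\,)^{-1}\theta_i).
\end{equation}

\emph{Step 4: the global datum.} By rigid GAGA, $\cE$ gives an algebraic $H$-torsor with connection on $\fX\times_{\Z_p}E$. Our frame extends it over the generic points of $X_k$. It then extends to an $H$-torsor on the regular surface $\fX\times_{\Z_p}\cO_E$ \cite[6.13]{CS}. The connection and the maps $p^{\langle\lambda,\rho\rangle}F$ on the $V_\lambda$ are integral at the generic points of $X_k$, hence integral everywhere.

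Let $\cP$ be the reduction of this torsor modulo $\varpi$. The generic frame defines a $B^-$-reduction of $\cP$, which extends over $X_k$ by properness. Let $\cL$ be its $T$-quotient. The reduction of $p^{\langle\lambda,\rho\rangle}F$ factors through $\Phi^*\cL_\lambda$, since it does so generically. It induces a regular map $\varphi_\lambda\colon\Phi^*\cL_\lambda\to\cL_\lambda$, generically equal to $\lambda(\bar t\,)$. This is a Hasse datum. The trace computation \eqref{trace} applies to it, so by (A) its eigensystem is $a$.

Finally, condition (a) of Definition \ref{param} holds generically, hence everywhere. So $\theta_i$ is a regular section of $\cL_{\alpha_i}\otimes\Omega$. It lies in $\Sel_i$ by \eqref{cart}.
\end{proof}

\section{Applications}

\subsection{Regular Hasse data}
We will use two properties of the Cartier operator. If $\eta$ has a pole of order $n\ge1$ at $w$, then $C(\eta)$ has a pole of order at most $1+\lfloor(n-1)/p\rfloor$ at $\Phi(w)$. Moreover the residue of $C(\eta)$ at $\Phi(w)$ equals the residue of $\eta$ at $w$.

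\begin{proof}[Proof of Theorem \ref{thmB}(ii)]
Let $\theta_i$ span $\Sel_i$. Away from $\bigcup D_i$, the torsor $\cL\times^TH$ with the connection $\nabla_\varphi+\theta$ is a parameter by Lemma \ref{ordinary}. We extend it over a point $w\in D_i$.

Let $z$ be a uniformizer at $w$. Let $e$ be a frame of $\cL$ at $w$, and let $\epsilon$ be the image under $\varphi\Phi^*$ of a frame at $\Phi(w)$. Then $\epsilon=e\,\alpha_i^\vee(z)$ up to an element of $T(\cO_w)$. In the frame $\epsilon$ the connection form is $\sum_j\eta_je_{\alpha_j}$, where $\eta_j=\varphi_{\alpha_j}^{-1}\theta_j$. For $j\ne i$ the form $\eta_j$ vanishes at $w$ to order at least $n_j=-\langle\alpha_j,\alpha_i^\vee\rangle$. The form $\eta_i$ has a pole of order exactly two. Its residue is zero because $C(\eta_i)=\theta_i$ is regular. So $\eta_i=dr+\eta'$, where $r$ has a simple pole and $\eta'$ is regular.

Extend $\cP_B$ over $w$ by the frame $\epsilon'=\epsilon\exp(-re_{\alpha_i})$. The connection form becomes
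$$\eta'e_{\alpha_i}+\sum_{j\ne i}\eta_j\sum_{n=0}^{n_j}\frac{r^n}{n!}(\ad e_{\alpha_i})^ne_{\alpha_j},$$
which is regular. By construction $\cP_B/U=\Phi^*\cL$.

In the copy of $\mathrm{SL}_2$ attached to $\alpha_i$ we have
$$\begin{pmatrix}1&r\\0&1\end{pmatrix}=
\begin{pmatrix}0&1\\-1&r^{-1}\end{pmatrix}
\begin{pmatrix}r^{-1}&0\\0&r\end{pmatrix}
\begin{pmatrix}1&0\\r^{-1}&1\end{pmatrix}.$$
The first factor is regular at $w$. Multiplying $\epsilon'$ by it gives a regular frame $\epsilon''$ of the $B^-$-reduction, and $\epsilon=\epsilon''\alpha_i^\vee(r^{-1})$ modulo $U^-$. Since $r^{-1}$ is a uniformizer, $\cP_{B^-}/U^-=\cL$ near $w$.

Conditions (a)--(c) of Definition \ref{param} hold at $w$ by continuity. We have built a parameter with Hasse datum $(\cL,\varphi)$. The zeros of $\varphi_\delta$ have order $\langle\delta,\alpha_i^\vee\rangle=2<p$, so Theorem \ref{thmC} applies.
\end{proof}

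\begin{rmrk}
The conditions $\operatorname{res}_w\eta_i=0$ for $w\in D_i$ are the Bethe ansatz equations of the Gaudin model. The frame change above is the usual way to remove such a singularity from a Miura oper \cite{Fr}.
\end{rmrk}

\begin{proof}[Proof of Theorem \ref{thmB}(i)]
The eigensystem satisfies the hypotheses of Theorem \ref{thmA}. So it also comes from a datum $(\cL',\varphi')$ with nonzero Selmer elements $\theta_i$. Both data are defined over a finite field $k$.

On a dense open subset of $X$ the maps $\varphi$ and $\varphi'$ are isomorphisms. There they correspond to $T(k)$-valued characters of the fundamental group \cite[\S4.1]{Ka0}. These characters agree on Frobenius elements, so the two data are generically isomorphic by Chebotarev's theorem. Hence there is an $X_*(T)$-valued divisor $Z=\sum\alpha_j^\vee Z_j$ with
$$\cL'_\lambda=\cL_\lambda(-\langle\lambda,Z\rangle),\qquad D'_j(w)=D_j(w)-Z_j(w)+pZ_j(\Phi(w)).$$
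Thus $\theta_i$ is a rational solution of the equation defining $\Sel_i$. We must show that it is a regular section of $\cL_{\alpha_i}\otimes\Omega$ over each closed point $x$.

Let $\lambda$ be a nonzero multiple of the $j$th fundamental weight. Then $a_x(\lambda)=0$ exactly when $D_j$ meets $x_\F$, and likewise for $D_j'$. So if $D_j$ misses $x_\F$, then $Z_j(w)=pZ_j(\Phi(w))$ on $x_\F$, and $Z_j$ vanishes there. By regularity we may therefore assume that exactly one $D_j$ meets $x_\F$. Then $Z=\alpha_j^\vee Z_j$ on $x_\F$, and $2Z_j$ is integral there.

Let $\nu=Z_j(\Phi(w))$ be the minimum of $Z_j$ on $x_\F$. Then $0\le D'_j(w)\le1+(p-1)\nu$. Since $p>3$, this gives $\nu\ge0$. So $\theta_i$ is regular over $x$ if $\langle\alpha_i,\alpha_j^\vee\rangle\ge0$.

If $\langle\alpha_i,\alpha_j^\vee\rangle<0$, then $\varphi_{\alpha_i}^{-1}$ is regular on $x_\F$ and vanishes at one of its points. As $C$ lowers pole orders greater than one, $\theta_i$ has at most simple poles on $x_\F$. Its residue at $\Phi(w)$ is $\varphi_{\alpha_i}^{-1}(w)$ times its residue at $w$. Since $\Phi$ is transitive on $x_\F$, all these residues vanish.

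For the last assertion of the theorem, note that under its hypothesis evaluation at a point of $D_i$ is injective on $\Sel_i$. So $\dim\Sel_i\le1$.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{coroper}]
The $\theta_i$ identify $\cL_{\alpha_i}$ with $\Omega^{-1}$. The $p$-curvature $\psi$ takes values in $\fu$ for a unique reduction $\cP_B$. In a frame of $\cP_B$, horizontality of $\psi$ gives $[a,\psi]\in\fu$ for the connection form $a$. As $\psi$ is regular, this forces $a\in\fb$. So $\cP_B$ is horizontal.

Modulo $[\fu,\fu]$, the section $-\psi$ gives horizontal isomorphisms $\Phi^*\Omega^{-1}\cong(\cP_B/U)_{\alpha_i}$. These define $\phi$, and we obtain a parameter.

On each component, $\dv\varphi_\lambda$ has degree $(p-1)(2g-2)\langle\lambda,\rho\rangle$. This is positive for nonzero $\lambda\in\Lambda^+$, so all $D_i$ are nonzero. An element of $\Sel_i$ is a locally constant function and is determined by its value on one component. Hence $\dim\Sel_i=1$. Hypothesis (iii) of Theorem \ref{thmC} is vacuous.
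\end{proof}

\begin{proof}[Proof of Corollary \ref{corsplit}]
The line bundle $\cL_{\alpha_i}\otimes\Omega$ has degree zero on each component. So a nonzero element of $\Sel_i$ vanishes nowhere. It is the same thing as an isomorphism $\cL_{\alpha_i}\cong\Omega^{-1}$ under which $C(\varphi_{\alpha_i}^{-1})=1$. Now apply Theorem \ref{thmB}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corbound}]
Take a Hasse datum as in Theorem \ref{thmA}. Since $\Sel_i\ne0$, we have $d_j(\alpha_i)\ge2-2g$ for all $i$ and $j$. Hence $d_j(\lambda)\ge(2-2g)\langle\lambda,\rho\rangle$, and
$$\deg\dv\varphi_\lambda=(1-p)\sum_jd_j(\lambda)\le m(p-1)(2g-2)\langle\lambda,\rho\rangle .$$
Every $x$ with $a_x(\lambda)=0$ lies under a zero of $\varphi_\lambda$.
\end{proof}

\end{document}
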